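\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\CS{\mathit{CS}}
\def\KHI{\mathit{KHI}}
\def\SFH{\mathit{SFH}}
\def\Top{\mathbf{Top}}
\def\If{I^{\flat}}
\def\Ff{F^{\flat}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Topological cobordisms and flat instanton homology]{Topological cobordisms and the functoriality of flat instanton homology}
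\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cobordism maps of Floer theory are defined for smooth cobordisms, and they depend on the smooth structure. We show that, in instanton theory, their leading terms are topological. Flat instanton homology, the homology of the leading part of the Floer differential for the Chern--Simons filtration, is functorial under topological cobordisms, smoothable or not. In particular, locally flat concordances of knots induce maps on it. As an application, two homeomorphic smooth self-cobordisms with $\chi+\sigma=0$ induce maps on ordinary instanton homology that, up to sign, have the same characteristic polynomial and differ by a nilpotent map. This applies to topologically isotopic self-concordances of a knot.
\end{abstract}

\maketitle

\section{Introduction}

Juh\'asz~\cite{Juh} showed that sutured Floer homology is a functor on a cobordism category of sutured manifolds, and deduced that decorated link cobordisms induce maps on link Floer homology. Kronheimer and Mrowka~\cite{KM-sut, KM-unknot} developed parallel theories using instantons. Such maps are now a basic tool for studying surfaces in four-manifolds. They obstruct ribbon concordance by the work of Zemke~\cite{Zem}, and they distinguish surfaces that are topologically isotopic~\cite{JMZ, DMS}.

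The last property shows that these functors do not extend to topological cobordisms. It leaves open how much of a cobordism map is determined by the underlying topological manifold, and whether any part of it makes sense when there is no smooth structure at all, as for the slice disks of Freedman~\cite{Fr, FQ}. Two obvious approaches fail. One cannot compose handle maps, since a four-dimensional cobordism with a handle decomposition is smoothable. And although a cobordism with vanishing Kirby--Siebenmann invariant becomes smoothable after summing with copies of $S^2\times S^2$, this operation kills the cobordism map.

In the present paper, we answer these questions for the leading term of the instanton maps. The instanton complex of a $3$-manifold $Y$ with an admissible bundle is filtered by energy. We call the homology of its leading part the \emph{flat instanton homology} $\If(Y)$. It has one summand for each component of the space of flat connections, and its dimension is at least that of the instanton homology $I(Y)$. Our main result, Theorem~\ref{thm:main}, assigns to every topological cobordism $Z$ from $Y_0$ to $Y_1$, marked as in Section~\ref{sec:cat}, a map
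\[
\Ff_Z \colon \If(Y_0) \to \If(Y_1).
\]
This depends only on the homeomorphism type of $Z$ relative to the boundary, it is functorial, and it is the leading term of the usual map whenever $Z$ is smooth. There is no hypothesis on the fundamental group or on the Kirby--Siebenmann invariant. The theorem covers based cobordisms of closed $3$-manifolds, special cobordisms of sutured manifolds, and locally flat concordances.

Here is the construction. Choose a closed simply-connected $M$ such that $Z\# M$ has a smooth structure $X$. Usually, $M$ cannot be split off smoothly. However, its second homology is carried by a smooth submanifold $P\subset X$ that is homotopy equivalent to a wedge of circles and spheres, and whose twisted intersection forms are all non-degenerate. We join $P$ to a thickened torus to remove reducible connections, and call the result $Q$. The flat connections on $\partial Q$ that extend over $Q$ form a Morse--Bott family, whose fundamental class is an element $\theta_Q\in \If(\partial Q)$. Then we set
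\[
\Ff_Z(x) = \Ff_{X\setminus \Int(Q)}(x\otimes \theta_Q).
\]
The class $\theta_Q$ is what $Q$ would contribute if the summand $M$ could be deleted from it. Most of the paper is spent on showing that the result is independent of $P$, $X$, and $M$.

The ingredients have a long history. The Chern--Simons filtration goes back to Fintushel and Stern~\cite{FS}, and was applied to homology cobordism by Daemi~\cite{Dae} and by Nozaki, Sato, and Taniguchi~\cite{NST}. Daemi, Lidman, Vela-Vick, and Wong~\cite{DLVW} used the fact that the leading term of a cobordism map counts flat connections to study smooth ribbon cobordisms; this is the closest earlier work that we know. The invariant of Furuta and Ohta~\cite{FO} is a count of the same kind on closed manifolds, and the groups $\If$ are analogous to the $SL(2,\C)$ Floer homology of Abouzaid and Manolescu~\cite{AM}. Splitting off a unimodular form along a $3$-manifold is an idea of Freedman and Taylor~\cite{FT}; see also Stong~\cite{St}. Our Lemma~\ref{lem:cork} is a known form of the cork theorem~\cite{FQ, CFHS, Mat}.

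The main theorem has consequences for smooth cobordisms. Let $W_0$ and $W_1$ be homeomorphic smooth cobordisms from $Y$ to itself with $\chi+\sigma=0$. In Theorem~\ref{thm:nil}, we show that, for a suitable choice of signs,
\[
F_{W_0}-F_{W_1} \colon I(Y)\to I(Y)
\]
is nilpotent, and that the two maps have the same characteristic polynomial. So eigenvalues never detect exotic structures on such cobordisms. For example, a smooth self-concordance of a knot that is topologically isotopic to the product acts unipotently, up to sign, on instanton knot homology.

Finally, we point out what we do not achieve. Our proofs use the Chern--Simons filtration, for which we know no counterpart in Heegaard Floer theory. So we prove nothing about the maps of~\cite{Juh} themselves; see Question~\ref{qn:SFH}.

\section{The category of topological cobordisms}\label{sec:cat}

All manifolds are oriented. We fix a field $\F$, and consider linear maps between Floer groups up to an overall sign.

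\begin{defn}
An \emph{admissible pair} $(Y,w)$ is a closed connected smooth $3$-manifold with a Hermitian line bundle that has odd degree on some closed oriented surface. A \emph{marking} is a smooth embedding $\tau\colon T^2\times[-1,1]\to Y$ such that $w$ has odd degree on $\tau(T^2\times\{0\})$.
\end{defn}

\begin{defn}
A \emph{cobordism} from $(Y_0,w_0,\tau_0)$ to $(Y_1,w_1,\tau_1)$ is a triple $(Z,w,\tau)$, where
\begin{enumerate}
\item $Z$ is a compact connected topological $4$-manifold with $\partial Z=-Y_0\sqcup Y_1$,
\item $w$ is a Hermitian line bundle extending $w_0$ and $w_1$,
\item $\tau\colon T^2\times[-1,1]\times[0,1]\to Z$ is a locally flat embedding that extends $\tau_0$ and $\tau_1$, and meets $\partial Z$ nowhere else.
\end{enumerate}
It is \emph{smooth} if all these data are. A \emph{homeomorphism} of cobordisms is the identity on the boundary, commutes with $\tau$, and is covered by an isomorphism of line bundles that is the identity over the boundary. Marked admissible pairs and homeomorphism classes of cobordisms form the category $\Top$.
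\end{defn}

We usually omit $w$ and $\tau$ from the notation. We write
\[
Z^\circ = Z\setminus \tau(T^2\times(-1,1)\times[0,1]) \quad\text{and}\quad c(Z)=\tfrac32\,(\chi(Z)+\sigma(Z)).
\]
The manifold $Z^\circ$ is connected, since a torus of odd degree does not separate $Y_0$. The number $c$ is additive under gluing along closed $3$-manifolds.

\begin{ex}\label{ex:based}
For any closed connected $Y$, the manifold $Y\# T^3$ is marked by a coordinate torus of $T^3$, with $w$ dual to a transverse circle. A connected topological cobordism with a framed arc joining its two ends gives a morphism of $\Top$, by summing with $T^3$ along the arc. This applies in particular to the cobordism between closures~\cite{KM-sut} determined by a special cobordism of sutured manifolds~\cite{Juh}, which now need not be smooth.
\end{ex}

\begin{ex}\label{ex:knots}
Let $K\subset S^3$ be a knot and $\Sigma$ a once-punctured torus. Glue $\Sigma\times S^1$ to the exterior of $K$, matching $\partial\Sigma$ with the longitude and $S^1$ with the meridian. Call the result $Y_K$. For curves $a,b\subset\Sigma$ meeting once, take $w$ dual to $a$, and mark $Y_K$ by $b\times S^1$. Over $\C$, the instanton knot homology $\KHI(K)$ is a generalized eigenspace of the point class acting on $I(Y_K)$; see~\cite[Section~7]{KM-sut}.

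A locally flat concordance from $K_0$ to $K_1$ has a normal bundle~\cite[Section~9.3]{FQ}. A \emph{framing} is an identification of a tubular neighborhood with $S^1\times D^2\times[0,1]$ that is standard at the ends. It plays the role of the decoration in~\cite{Juh}. Gluing $\Sigma\times S^1\times[0,1]$ to the exterior of a framed concordance gives a cobordism from $Y_{K_0}$ to $Y_{K_1}$ with $c=0$.
\end{ex}

\section{Flat instanton homology}\label{sec:flat}

\subsection{The instanton complex}
We first recall the standard theory; see~\cite{Don}, \cite[Section~7]{KM-sut}, and~\cite[Section~3]{KM-knot}. We use $U(2)$ connections inducing a fixed connection on the determinant $w$, modulo gauge transformations of determinant one. We write $F_A$ for the trace-free curvature, and call $A$ \emph{flat} if $F_A=0$. For an admissible pair, the space $\cR(Y)$ of flat connections is compact, has finitely many components, and consists of irreducibles.

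Given a metric and a generic holonomy perturbation $f$, the complex $C(Y)$ is generated over $\F$ by the finitely many critical points of $\CS+f$, all non-degenerate. Its differential $\partial$ counts instantons of index one on $\R\times Y$, and its homology is $I(Y)$. A smooth connected cobordism $W$ from $Y_1\sqcup\dots\sqcup Y_r$ to $Y'$, with $r\ge0$ and all ends admissible, gives a chain map
\[
m_W\colon C(Y_1)\otimes\dots\otimes C(Y_r)\to C(Y')
\]
that counts instantons of index zero. No marking is needed here. The induced map is $F_W$. Independence of auxiliary choices, and the composition law for gluing along one end, are given by chain homotopies that count instantons of index $-1$ in one-parameter families. All perturbations can be chosen arbitrarily small.

The topological energy $\kappa$ of a connection is given by
\[
8\pi^2\kappa(A)=\|F_A^-\|^2-\|F_A^+\|^2,
\]
and we normalize $\CS$ so that its drop across a cobordism is $8\pi^2\kappa$. Both $\kappa$ and the index are additive under gluing. On a closed manifold $X$, we have $\ind=8\kappa-c(X)$.

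\begin{lem}\label{lem:energy}
Fix a metric on $W$ with cylindrical ends, and let $\varepsilon>0$.
\begin{enumerate}
\item For all sufficiently small perturbations, every instanton has $\kappa\ge-\varepsilon$. This also holds uniformly in compact families of metrics and in neck-stretching families.
\item Suppose that $A_n$ are instantons for perturbations tending to zero, and that $\kappa(A_n)\to0$. Then a subsequence converges on compact sets, modulo gauge, to a flat connection $\rho$. Along each end $Y$, the distance from $A_n$ to the component of $\cR(Y)$ containing $\rho|_Y$ tends to zero uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
Along an end or a neck, $\CS+f$ is non-increasing, so this region contributes at least $-2\sup|f|$ to $8\pi^2\kappa$. On the remaining compact part, $\|F_A^+\|$ is bounded by a constant times the size of the perturbation. This proves (1).

In (2), it follows that the total drop of the perturbed functional along each end tends to zero. Hence so does the $L^2$ norm of the curvature, on the compact part and uniformly on all bands $[t,t+1]\times Y$. By Uhlenbeck's theorem, a subsequence converges to a flat connection, and $A_n$ is uniformly close to $\cR(Y)$ along each end. By continuity in $t$, it stays near a single component.
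\end{proof}

\subsection{Levels and leading terms}
Let $\alpha$ be a generator of $C(Y)$. Choose a compact $X$ bounded by $Y$ over which $w$ extends, and a connection $A$ on $X$ with limit $\alpha$. Set
\[
\ell(\alpha)=\ind(A)-8\kappa(A)+c(X).
\]
Capping off with a fixed manifold bounded by $-Y$ and using the index formula, we see that this real number is independent of $X$ and $A$. By additivity, a connection $A$ on $W$ with limits $\alpha_1,\dots,\alpha_r$ and $\beta$ satisfies
\begin{equation}\label{eq:level}
\ell(\beta)=\sum_j\ell(\alpha_j)+\ind(A)+c(W)-8\kappa(A).
\end{equation}

Let $\Lambda(Y)$ be the set of numbers $n/2-8\kappa(A)$, where $n\in\Z$ and $A$ is a connection on $X$ that is flat on $Y$. Since $\CS$ is locally constant on $\cR(Y)$, this set is finite modulo $\frac12\Z$. When the perturbation is small, $\alpha$ is close to $\cR(Y)$, and so $\ell(\alpha)$ is close to $\Lambda(Y)$.

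\begin{defn}
The \emph{level} $\lambda(\alpha)$ is the element of $\Lambda(Y)$ nearest to $\ell(\alpha)$.
\end{defn}

For sufficiently small perturbations, every instanton $A$ as above satisfies
\begin{equation}\label{eq:ineq}
\lambda(\beta)\le\sum_j\lambda(\alpha_j)+\ind(A)+c(W).
\end{equation}
Indeed, the difference of the two sides lies in a fixed closed discrete subset of $\R$, and by~\eqref{eq:level} and Lemma~\ref{lem:energy} it is less than any prescribed positive number. If equality holds, then $\kappa(A)$ is close to zero.

So $\partial$ raises the level by at most $1$, the map $m_W$ by at most $c(W)$, and the chain homotopies by at most $c(W)-1$. The \emph{leading term} of each of these maps is the part that attains the bound. We denote the first two by $\partial^\flat$ and $m_W^\flat$.

\begin{defn}
The \emph{flat instanton homology} $\If(Y)$ is the homology of the complex $(C(Y),\partial^\flat)$, graded by level. For a smooth cobordism $W$, we write $\Ff_W$ for the map induced by $m_W^\flat$.
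\end{defn}

\begin{prop}\label{prop:smooth}
The groups $\If(Y)$ and the maps $\Ff_W$ are well-defined and satisfy the composition law. The map $\Ff_W$ raises the level by $c(W)$, and $\dim I(Y)\le\dim\If(Y)$. There is a splitting
\[
\If(Y)=\bigoplus_{\cC\in\pi_0(\cR(Y))}\If(Y,\cC).
\]
The part of $\Ff_W$ from $\bigotimes_j\If(Y_j,\cC_j)$ to $\If(Y',\cC')$ vanishes unless some flat connection on $W$ has boundary values in $\cC_1,\dots,\cC_r$ and $\cC'$.
\end{prop}

\begin{proof}
Take leading terms in the identity $\partial^2=0$, in the chain map identities, and in the chain homotopy identities. Applied to product cobordisms, this gives a transitive system of isomorphisms, first for all sufficiently small perturbations with a fixed metric, and then for all metrics. Applied to general cobordisms, it shows that $\Ff_W$ is well-defined and satisfies the composition law. The rank of $\partial$ is at least the rank of its leading term, which gives the inequality.

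Each generator is close to a unique component of $\cR(Y)$. The instantons counted by leading terms have $\kappa$ close to zero, so part (2) of Lemma~\ref{lem:energy} gives the last two claims.
\end{proof}

\section{The map associated with a core}\label{sec:cores}

\begin{defn}
A \emph{core} is a compact smooth $4$-manifold $P$, possibly empty, each of whose components $P'$ has the following properties:
\begin{enumerate}
\item $P'$ is homotopy equivalent to a wedge of circles and $2$-spheres,
\item $\partial P'$ is connected, and $\pi_1(\partial P')\to\pi_1(P')$ is onto,
\item for every $\rho\colon\pi_1(P')\to SO(3)$, the intersection form on $H_2(P';\R^3_\rho)$ is non-degenerate.
\end{enumerate}
A \emph{block} is a boundary sum $Q=P\,\natural\,(T^2\times D^2)$, where $P$ is a non-empty connected core, together with a line bundle that is trivial on $P$ and has odd degree on $T^2$.
\end{defn}

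The boundary of a block is admissible. Let $\cC_Q\subset\cR(\partial Q)$ consist of the flat connections that extend flatly over $Q$.

\begin{lem}\label{lem:theta}
Let $Q$ be a block, and let $k$ be the rank of the free group $\pi_1(P)$. Then $\cC_Q\cong SU(2)^k$ is a Morse--Bott component of $\cR(\partial Q)$. The lowest non-zero level of $\If(\partial Q,\cC_Q)$ is $c(Q)-3b^+(P)$, and it is one-dimensional.
\end{lem}

\begin{proof}
A flat connection on $Q$ is a conjugacy class of tuples $(u,v,g_1,\dots,g_k)$ in $SU(2)$ with $[u,v]=-1$. The pairs $(u,v)$ form a single free $SO(3)$-orbit, so $\cR(Q)\cong SU(2)^k$. This embeds in $\cR(\partial Q)$ by property (2).

Take coefficients in $\ad\rho$ for $\rho\in\cR(Q)$. The torus is acyclic, so $\dim H^1(Q)=3k$, and $H_2(Q)=H_2(P)$ has dimension $3b_2(P)$. We have $H^1(Q,\partial Q)\cong H_3(Q)=0$. Furthermore, $H^2(Q,\partial Q)\to H^2(Q)$ is an isomorphism by property (3). Hence
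\begin{equation}\label{eq:H1}
H^1(Q;\ad\rho)\cong H^1(\partial Q;\ad\rho).
\end{equation}
So the Zariski tangent spaces of $\cR(\partial Q)$ along $\cC_Q$ have dimension $3k$. This proves the first claim.

Choose loops in $\partial P$ that represent the basis of $\pi_1(P)$. Let $f_Q$ be the holonomy perturbation obtained by averaging $\sum_i(\tr g_i-2)$ over parallel copies of these loops. On $\cC_Q$, it is a Morse function whose critical points are those $p$ where every $g_i=\pm1$. At these points, $df_Q$ vanishes in all directions. By the implicit function theorem, for small $\varepsilon>0$, they are the only critical points of $\CS+\varepsilon f_Q$ near $\cC_Q$, and they are non-degenerate. A much smaller perturbation achieves transversality elsewhere.

We compute the level of $p$ from its flat extension to $Q$, whose adjoint is trivial on $P$. Both $H^1(Q,\partial Q)\to H^1(Q)$ and $H^2(Q)\to H^2(\partial Q)$ are zero, and the connection is irreducible. So, by~\cite{APS}, the unperturbed operator on exponentially decaying forms has no kernel, and its cokernel is the positive part of $H^2(Q)$. Its index is therefore $-3b^+(P)$. The perturbation adds to this the number $n(p)$ of positive eigenvalues of the Hessian of $f_Q|_{\cC_Q}$ at $p$. Thus
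\[
\lambda(p)=c(Q)-3b^+(P)+n(p).
\]
As each $n(p)$ is divisible by three, $\partial^\flat$ vanishes on this summand. Finally, $n(p)=0$ only at the maximum $g_1=\dots=g_k=1$.
\end{proof}

\begin{defn}
Let $\theta_Q\in\If(\partial Q,\cC_Q)$ be the class of this maximum.
\end{defn}

The lemma holds equally with integer coefficients, and then $\theta_Q$ generates the lowest level. So, up to sign, $\theta_Q$ depends only on the admissible pair $\partial Q$ and the component $\cC_Q$. The following is the only instanton count that we need.

\begin{prop}\label{prop:nest}
Let $Q$ be a block with core $P$. Let $Q_1,\dots,Q_r\subset\Int(Q)$ be disjoint blocks with cores $P_j$ and the restricted line bundles, where $r\ge0$. Suppose that $\sum_j b_2(P_j)=b_2(P)$, and that every loop in $P_j$ is freely homotopic in $Q$ to a loop in $P$. If $E=Q\setminus\bigcup_j\Int(Q_j)$, then
\[
\Ff_E(\theta_{Q_1}\otimes\dots\otimes\theta_{Q_r})=\pm\theta_Q.
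\]
\end{prop}

\begin{proof}
Let $\cM$ be the space of flat connections on $E$ that restrict to $\cC_{Q_j}$ for every $j$. These extend uniquely over $Q$, so $\cM\cong\cC_Q$. By Proposition~\ref{prop:smooth}, the left-hand side lies in $\If(\partial Q,\cC_Q)$.

The maps $H_2(P_j;\R)\to H_2(Q;\R)/\langle[T^2]\rangle=H_2(P;\R)$ preserve the non-degenerate intersection forms and have orthogonal images. Comparing ranks, we get $\sum_j b^+(P_j)=b^+(P)$. So the left-hand side has the same level as $\theta_Q$, and is a multiple of it.

Let $\rho_0\in\cM$ be the maximum of $f_Q$. Its holonomy on each $P_j$ is central. Changing the signs of some traces, we can assume that $\rho_0$ also restricts to the maximum of each $f_{Q_j}$. For a connection $A$ on $E$, put
\[
\varphi(A)=K f_Q(A|_{\partial Q})-\sum_j f_{Q_j}(A|_{\partial Q_j}).
\]
All these functions vanish to second order at $\rho_0$, which is the unique and non-degenerate maximum of $f_Q$ on $\cM$. So we can fix $K>0$ such that
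\begin{equation}\label{eq:phi}
\varphi(\rho)\le-d(\rho,\rho_0)^2 \quad\text{for every } \rho\in\cM.
\end{equation}
We use the perturbations $\varepsilon f_{Q_j}$ on the incoming ends and $\varepsilon Kf_Q$ on the outgoing end, cut off in collars inside $E$. Then $\rho_0$ is an instanton of index zero joining the maxima. We claim that, for small $\varepsilon$, there is no other.

Let $A$ be such an instanton; it has $\kappa(A)=0$ by~\eqref{eq:level}. By Lemma~\ref{lem:energy}, it is close to $\cM$ on $E$, and it stays close to $\cC_{Q_j}$ and $\cC_Q$ along the ends. Near these components, we use the branch of $\CS$ that vanishes on them. Monotonicity along the ends gives
\[
(\CS+\varepsilon f_{Q_j})(A|_{\partial Q_j})\le0\le(\CS+\varepsilon Kf_Q)(A|_{\partial Q}).
\]
Writing $a=\|F_A\|_{L^2(E)}$, we obtain
\begin{equation}\label{eq:a}
a^2\le\varepsilon\varphi(A)+2\|F_A^+\|_{L^2(E)}^2.
\end{equation}
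The Mayer--Vietoris sequence and~\eqref{eq:H1} for the $Q_j$ show that $H^1(E;\ad\rho)\cong H^1(Q;\ad\rho)=T_\rho\cM$ for $\rho\in\cM$. So, in Coulomb gauge, the linearization of the curvature is bounded below on the normal space of $\cM$. Hence there is a $\rho\in\cM$ such that $\|A-\rho\|_{L^2_1(E)}\le Ca$ in some gauge, where $C$ denotes constants independent of $\varepsilon$. Put $b=d(\rho,\rho_0)$. The gradient of a holonomy perturbation is Lipschitz in $L^2$, and ours vanish at $\rho_0$. Together with~\eqref{eq:phi}, this gives
\[
\varphi(A)\le-b^2+Ca(a+b)\quad\text{and}\quad\|F_A^+\|_{L^2(E)}\le C\varepsilon(a+b).
\]
Substituting into~\eqref{eq:a},
\[
a^2+\varepsilon b^2\le C\varepsilon a(a+b)+C\varepsilon^2(a+b)^2.
\]
For small $\varepsilon$, this forces $a=b=0$. So $A=\rho_0$ on $E$. The perturbed functionals are then constant along the ends, and $A=\rho_0$ everywhere.

The same computation applies to the linearized equation at $\rho_0$, with each function replaced by its quadratic part. It shows that every decaying solution is an infinitesimal gauge transformation. As the index is zero, $\rho_0$ is regular. We used only monotonicity along the ends, so there are no broken instantons with these limits and this energy either. Hence the count remains $\pm1$ after the much smaller perturbations needed for transversality.
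\end{proof}

Now let $X$ be a smooth cobordism from $Y_0$ to $Y_1$ as in Section~\ref{sec:cat}. A \emph{core in $X$} is a submanifold $P\subset\Int(X^\circ)$ that is a core, and on which $w$ is trivial. Let $B=\tau(T^2\times\Delta)$, where $\Delta$ is a disk in the interior of $[-1,1]\times[0,1]$. Join each component of $P$ to a fixed small ball in $\partial B$ by a thickened arc. The result is a block $Q$.

\begin{defn}
We set $\Ff_{X,P}(x)=\Ff_{X\setminus\Int(Q)}(x\otimes\theta_Q)$ for $x\in\If(Y_0)$.
\end{defn}

\begin{lem}\label{lem:nest}
The map $\Ff_{X,P}$ is independent of $\Delta$ and of the arcs. We have $\Ff_{X,\emptyset}=\Ff_X$. If $P\subset\Int(P')$ are cores in $X$ with $b_2(P)=b_2(P')$, then $\Ff_{X,P}=\Ff_{X,P'}$.
\end{lem}

\begin{proof}
Different disks $\Delta$ are isotopic. Two systems of arcs can be made disjoint, and using both at once gives a block that contains the two original ones. If $P\subset\Int(P')$, we can choose the block for $P$ inside the block for $P'$. In both cases, the claim follows from the composition law and Proposition~\ref{prop:nest} with $r=1$. The case $r=0$ gives $\Ff_{X,\emptyset}=\Ff_X$.
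\end{proof}

\section{Removing a simply-connected summand}\label{sec:summand}

\begin{defn}
A \emph{summand} of a smooth cobordism $X$ is a connected, simply-connected open set $U\subset\Int(X^\circ)$ such that $w|_U$ is trivial and $H_2(U)$ is free of finite rank, with unimodular intersection form. A \emph{spine} of $U$ is a finite connected $2$-complex $K\subset U$ that is homotopy equivalent to a wedge of circles and $2$-spheres, and for which $H_2(K)\to H_2(U)$ is an isomorphism.
\end{defn}

Complexes are piecewise linear in a smooth triangulation, and regular neighborhoods are taken to be smooth. A regular neighborhood of a connected $2$-complex satisfies property (2) of a core by general position.

We call a piecewise linear map from a finite $2$-complex $L$ to $U$ \emph{thin} if it is injective outside a finite set. If $L$ is connected, then the image is homotopy equivalent to the wedge of $L$ with some circles. By general position, every map can be made thin, and homotopic thin maps are homotopic through thin maps. Indeed, the track of a homotopy is a level-preserving map from a $3$-complex to a $5$-manifold, and generically its singular set is a graph that meets each level in a finite set. Both statements hold relative to a subcomplex on which the map is a fixed embedding.

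Spines exist: take the image of a thin map from a wedge of spheres that represents a basis of $H_2(U)=\pi_2(U)$. Given a spine $K$, let $L$ be obtained from $K$ by attaching disks along a free basis of $\pi_1(K)$. Then $L$ is simply-connected and $H_2(L)=H_2(K)$, so $L$ is homotopy equivalent to a wedge of spheres. A \emph{capping} of $K$ is a thin map $L\to U$ extending the inclusion.

The image of a capping is again a spine, and its regular neighborhood $P$ is a core. To check property (3), note that every $\rho\colon\pi_1(P)\to SO(3)$ is trivial near $K$, and that $K$ carries $H_2(P;\R^3_\rho)$. So the twisted form is a sum of three copies of the form of $U$.

\begin{prop}\label{prop:summand}
The map $\Ff_{X,P}$ is the same for all cores $P\subset U$ that are regular neighborhoods of spines of $U$.
\end{prop}

\begin{proof}
We first show that all cappings of a fixed spine $K$ give the same map, which we denote by $J(K)$. Let $e\colon L\to U$ and $e'\colon L'\to U$ be two cappings, and let $P$ be the core given by $e$. As $\pi_1(K)\to\pi_1(P)$ is trivial, there is a capping $e''\colon L'\to\Int(P)$. Since $\pi_2(K)\to\pi_2(U)$ is onto, we can choose $e''$ to be homotopic to $e'$ in $U$ relative to $K$. By Lemma~\ref{lem:nest}, the cappings $e$ and $e''$ give the same map. Join $e''$ to $e'$ through cappings $e_t$. For $s$ close to $t$, the image of $e_s$ lies in the interior of the core given by $e_t$. So the associated map is locally constant in $t$, again by Lemma~\ref{lem:nest}.

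Next, suppose that $K'$ is a spine lying in a regular neighborhood of $K$ inside $\Int(P)$. Then $\pi_1(K')\to\pi_1(P)$ is trivial, so $K'$ has a capping in $\Int(P)$. Hence $J(K')=J(K)$.

Fix a basis of $H_2(U)$. By the last paragraph, we can replace any spine by the image of a thin map from a wedge of spheres representing this basis, without changing $J$. Any two such maps are homotopic through thin maps, and $J$ is locally constant along the homotopy for the same reason. So $J(K)$ is independent of $K$.

Finally, if a regular neighborhood of $K$ is itself a core, then its map is $J(K)$ by Lemma~\ref{lem:nest}.
\end{proof}

We denote this map by $\Ff_{X,U}$. By Lemma~\ref{lem:nest}, it can also be computed from a disconnected core that becomes a regular neighborhood of a spine when its components are joined by arcs.

\begin{lem}\label{lem:stab}
Let $S$ be $S^2\times S^2$, $\C P^2$, or $\overline{\C P}{}^2$. Form $X\#S$ at a point of $U$, with $w$ trivial on the new summand. Then $\Ff_{X\#S,\,U\#S}=\Ff_{X,U}$.
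\end{lem}

\begin{proof}
Choose a core $P$ as in Proposition~\ref{prop:summand}, and a ball $O\subset U\setminus P$ in which the sum is taken. The two maps can be computed from the cores $P\sqcup(O\#S)$ and $P\sqcup O$. The corresponding blocks have the same complement and the same $\cC_Q$.
\end{proof}

\section{Construction of the cobordism map $\Ff_Z$}\label{sec:construction}

\subsection{Results from smoothing theory}
We use the following facts. Homeomorphisms between smooth manifolds are assumed to be diffeomorphisms near the boundary.

\begin{enumerate}
\item[(T1)] A compact connected topological $4$-manifold whose Kirby--Siebenmann invariant $\ks$ vanishes is smoothable after summing with copies of $S^2\times S^2$ \cite[Section~8.6]{FQ}. Closed simply-connected $4$-manifolds are classified by their intersection form and $\ks$, and both values of $\ks$ occur~\cite{Fr, FQ}.
\item[(T2)] A homeomorphism $f\colon W_0\to W_1$ of compact smooth $4$-manifolds has a Casson--Sullivan invariant $\cs(f)\in H^3(W_0,\partial W_0;\Z_2)\cong H_1(W_0;\Z_2)$. It is the only obstruction to extending the smooth structure on the boundary of the mapping cylinder of $f$ to its interior~\cite{KS}. It is invariant under isotopy, and additive under composition and gluing. If it vanishes, then the mapping cylinder becomes a smooth $s$-cobordism relative to the boundary.
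\item[(T3)] There is a self-homeomorphism of $(S^1\times D^3)\#(S^2\times S^2)$ that is the identity on the boundary and has $\cs\ne0$; see Galvin~\cite{Gal}.
\item[(T4)] Let $h$ be a homeomorphism from $D^j\times\R^{4-j}$ to a smooth manifold. If $j\le1$, then a compactly supported isotopy, fixed near the boundary, makes $h$ a local diffeomorphism near $D^j\times\{0\}$. If $j=2$, the same holds with $D^2\times\{0\}$ replaced by a smoothly immersed disk that is regularly homotopic to it relative to the boundary. This is Quinn's handle straightening theorem~\cite[Theorem~2.2.2]{Qu}; see also~\cite[Section~8.1]{FQ}.
\end{enumerate}

The next lemma is essentially contained in~\cite[Section~7.1]{FQ}, and rests on Casson's finger moves~\cite{Cas}. We include the proof since we need its precise form.

\begin{lem}\label{lem:cork}
Let $\cW$ be a smooth $s$-cobordism, relative to the boundary, between compact connected $4$-manifolds $W_0$ and $W_1$. Then $\cW$ is a product outside a sub-cobordism $\cN$ between connected cores $N_i\subset\Int(W_i)$. Here $\cN$ is homotopy equivalent to a wedge of circles, and both inclusions $N_i\to\cN$ are homotopy equivalences.
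\end{lem}

\begin{proof}
Put $\pi=\pi_1(\cW)$. Choose a handle decomposition with only $2$- and $3$-handles such that, in the middle level $H$, the belt spheres $A_1,\dots,A_n$ and the attaching spheres $B_1,\dots,B_n$ have $\Z\pi$-valued intersection numbers $\delta_{ij}$. Write $A=\bigcup A_i$ and $B=\bigcup B_j$.

Let $G$ be the kernel of $\pi_1(H\setminus(A\cup B))\to\pi$. Both $H\setminus A$ and $H\setminus B$ have fundamental group $\pi$. So $G$ is normally generated by the meridians of $A$, and also by those of $B$. It is perfect, since its abelianization is the cokernel of the map $H_2(H;\Z\pi)\to(\Z\pi)^{2n}$ given by intersecting with the spheres. Hence $G$ is normally generated by finitely many commutators, each of a conjugate of a meridian of $A$ with a conjugate of a meridian of $B$. A finger move of $B$ through $A$ kills such a commutator. So, after isotoping $B$, we can assume that $G=1$.

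Pair up the excess points of $A\cap B$ by disjoint Whitney circles that are null-homotopic in $H$. As $G=1$, these bound generically immersed disks whose interiors miss $A\cup B$. Join the components of the union of the spheres and the disks by arcs, and let $V$ be a regular neighborhood of the result.

Up to homotopy, $A\cup B$ is a graph with one edge for each intersection point and a sphere attached at each vertex. Each disk identifies two edges, and intersections among the disks add circles. So $V$ is homotopy equivalent to the wedge of the spheres $A_i$ and $B_j$ with some circles. Over $\Z[\pi_1(V)]$, the intersection matrix of $A$ and $B$ is diagonal with unit entries.

Let $\cN$ be the part of $\cW$ lying over $V$, including all the handles. Up to homotopy, it is obtained from $V$ by attaching $3$-cells along $A$ and $B$, so it is a wedge of circles. Its complement is a product. Its ends $N_0$ and $N_1$ are obtained from $V$ by surgery on $A$ and $B$, respectively.

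Pushing across the disks, we can homotope $B_i$ in $V$ until it meets $A$ in a single point of $A_i$. So the meridians of $A$ are null-homotopic in $V\setminus A$, and
\[
\pi_1(N_0)=\pi_1(V\setminus A)=\pi_1(V)=\pi_1(\cN).
\]
The handle complex of $(\cN,N_0)$ is acyclic over $\Z[\pi_1(V)]$, so $N_0\to\cN$ is a homotopy equivalence. The same holds for $N_1$. Finally, $\partial N_i=\partial V$ is connected, and its fundamental group maps onto $\pi_1(V)$.
\end{proof}

\subsection{Independence of the smooth structure}

\begin{prop}\label{prop:homeo}
Let $f\colon X_0\to X_1$ be a homeomorphism between smooth cobordisms that maps a summand $U_0$ onto a summand $U_1$. Then $\Ff_{X_0,U_0}=\Ff_{X_1,U_1}$.
\end{prop}

\begin{proof}
Choose a spine of $U_0$. Thicken its simplices to handles, and apply (T4) to these in order of increasing index. After an isotopy of $f$ supported in $U_0$, it is a local diffeomorphism near a complex $K$ that differs from the original spine by finitely many double points in the $2$-simplices. So $K$ is a spine. Cap it, and apply (T4) again, to the simplices not in $K$. This changes only the capping. We obtain a core $P\subset U_0$ near which $f$ is a diffeomorphism. By Proposition~\ref{prop:summand}, the two maps can be computed from $P$ and $f(P)$.

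First, suppose that $\cs(f)=0$ in $H_1(X_0^\circ;\Z_2)$. Let
\[
W_0=X_0^\circ\setminus\Int(P)\quad\text{and}\quad W_1=X_1^\circ\setminus\Int(f(P)).
\]
Since the intersection form of $P$ is unimodular, the map
\[
H_2(X_0^\circ;\Z_2)\to H_2(X_0^\circ,W_0;\Z_2)\cong H_2(P,\partial P;\Z_2)
\]
is onto. So $H_1(W_0;\Z_2)$ injects into $H_1(X_0^\circ;\Z_2)$, and $\cs(f|_{W_0})=0$. By (T2), the mapping cylinder of $f|_{W_0}$ is a smooth $s$-cobordism. The line bundle extends over it.

Let $N_0$ and $N_1$ be given by Lemma~\ref{lem:cork}. The complements of $P\sqcup N_0$ in $X_0$ and of $f(P)\sqcup N_1$ in $X_1$ are diffeomorphic, compatibly with the ends, the markings, and the line bundles. Under this diffeomorphism, a flat connection extends over $N_0$ if and only if it extends over $N_1$, since both conditions mean that it extends over $\cN$. So the two blocks have the same complement and the same $\cC_Q$. Using Lemma~\ref{lem:nest} twice,
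\[
\Ff_{X_0,P}=\Ff_{X_0,P\sqcup N_0}=\Ff_{X_1,f(P)\sqcup N_1}=\Ff_{X_1,f(P)}.
\]

Now consider the general case. Pick a small ball $O\subset U_0\setminus P$ near which $f$ is a diffeomorphism. Represent $\cs(f)$ by an embedded circle in $\Int(X_0^\circ)\setminus P$ with a tubular neighborhood $\nu\cong S^1\times D^3$ that contains $O$ in its interior and misses $P$. Sum with $S^2\times S^2$ inside $O$ and $f(O)$. We denote the results by $X_i^+$, $U_i^+$, $\nu^+$, $O^+$, and $f^+$.

Let $g$ be the homeomorphism of $\nu^+$ given by (T3), extended to $X_0^+$ by the identity. Then $\cs(f^+\circ g)=0$. Put $U'=g^{-1}(U_0^+)$. By the first case and Lemma~\ref{lem:stab},
\[
\Ff_{X_0^+,U'}=\Ff_{X_1^+,U_1^+}=\Ff_{X_1,U_1}.
\]
The open set $g^{-1}(\Int(O^+))\subset\nu^+\cap U'$ is a summand of $X_0^+$. Let $P'$ be the core given by a capped spine of it. Then $P\sqcup P'$ lies in $U'$ and carries $H_2(U')$. Furthermore, $\nu^+$ is a core with $b_2(\nu^+)=b_2(P')=2$. Hence
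\[
\Ff_{X_0^+,U'}=\Ff_{X_0^+,P\sqcup P'}=\Ff_{X_0^+,P\sqcup\nu^+}=\Ff_{X_0,P\sqcup\nu}=\Ff_{X_0,P}=\Ff_{X_0,U_0}.
\]
The second and fourth equalities follow from Lemma~\ref{lem:nest}. The third holds because the two blocks have the same complement and the same $\cC_Q$.
\end{proof}

\begin{defn}\label{def:main}
Let $Z$ be a topological cobordism. Applying (T1) to $Z^\circ$, choose a closed simply-connected $M$ and a smooth cobordism $X$ homeomorphic to $Z\#M$, where the sum is taken in $\Int(Z^\circ)$ and $w$ is trivial on $M$. Let $U\subset X$ be the punctured copy of $M$. We define
\[
\Ff_Z=\Ff_{X,U}.
\]
\end{defn}

\begin{lem}\label{lem:welldef}
The map $\Ff_Z$ depends only on the homeomorphism class of $Z$.
\end{lem}

\begin{proof}
Let $(M_0,X_0)$ and $(M_1,X_1)$ be two choices. Then $\ks(M_0)=\ks(Z^\circ)=\ks(M_1)$. By Lemma~\ref{lem:stab}, we can add copies of $\C P^2$ and $\overline{\C P}{}^2$ until the forms of $M_0$ and $M_1$ are odd, indefinite, and of the same rank and signature. Then $M_0$ and $M_1$ are homeomorphic by (T1). Since connected sum is well-defined~\cite{Qu}, there is a homeomorphism of cobordisms $X_0\to X_1$ that maps $U_0$ onto $U_1$. Now apply Proposition~\ref{prop:homeo}.
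\end{proof}

\section{Properties of the cobordism map $\Ff_Z$}

\subsection{Functoriality}

\begin{thm}\label{thm:main}
The assignments $Y\mapsto\If(Y)$ and $Z\mapsto\Ff_Z$ form a functor from $\Top$ to the category of finite-dimensional $\F$-vector spaces and linear maps up to sign. It has the following properties.
\begin{enumerate}
\item For any smooth structure on $Z$, the map $\Ff_Z$ is induced by the leading term of the instanton chain map.
\item The map $\Ff_Z$ raises the level by $\frac32(\chi(Z)+\sigma(Z))$.
\item The part of $\Ff_Z$ from $\If(Y_0,\cC_0)$ to $\If(Y_1,\cC_1)$ vanishes unless some projectively flat bundle on $Z$ with determinant $w$ has boundary values in $\cC_0$ and $\cC_1$.
\end{enumerate}
\end{thm}

\begin{proof}
If $Z$ is smooth, take $M=S^4$ and use Lemma~\ref{lem:nest}. This proves (1). In particular, product cobordisms induce the identity.

Let $Z_1$ and $Z_2$ be composable. For $j\in\{1,2\}$, choose $M_j$, $X_j$, and $U_j$ as in Definition~\ref{def:main}, together with a core $P_j\subset U_j$ as in Proposition~\ref{prop:summand} and its block $Q_j$. Then $X=X_1\cup X_2$ is homeomorphic to $(Z_2\circ Z_1)\#(M_1\#M_2)$, and we can take the corresponding summand to contain $U_1\cup U_2$. So $\Ff_{Z_2\circ Z_1}=\Ff_{X,P_1\sqcup P_2}$.

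Fix $t\in T^2$, and choose the arcs of $Q_1$ and $Q_2$ to run at the point $t$ while they are in the image of $\tau$. Replace the two disks $\Delta_1$ and $\Delta_2$ by a single disk containing both. After a slight thickening, this gives a block $Q$ for $P_1\sqcup P_2$ that contains $Q_1\sqcup Q_2$, and Proposition~\ref{prop:nest} applies with $r=2$. By the smooth composition law,
\begin{align*}
\Ff_{Z_2}\Ff_{Z_1}(x)&=\pm\Ff_{X\setminus\Int(Q_1\cup Q_2)}(x\otimes\theta_{Q_1}\otimes\theta_{Q_2})\\
&=\pm\Ff_{X\setminus\Int(Q)}(x\otimes\theta_Q)=\pm\Ff_{Z_2\circ Z_1}(x).
\end{align*}

For (2), Lemma~\ref{lem:theta} shows that $\Ff_Z$ raises the level by
\[
c(X\setminus\Int(Q))+c(Q)-3b^+(M)=c(X)-3b^+(M)=c(Z).
\]
For (3), Proposition~\ref{prop:smooth} gives a flat connection on $X\setminus\Int(Q)$ with boundary values in $\cC_0$, $\cC_1$, and $\cC_Q$. It extends over $X$, and descends to $Z$ since $M$ is simply-connected.
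\end{proof}

By Example~\ref{ex:knots}, the group $\If(Y_K)$ is therefore functorial under framed locally flat concordances.

\begin{cor}
If the product cobordism of $Y$ is homeomorphic to a composition of topological cobordisms through $Y'$, then $\If(Y)$ is a graded summand of $\If(Y')$, up to a shift of level. In particular, $\dim I(Y)\le\dim\If(Y')$.
\end{cor}

\begin{proof}
The identity of $\If(Y)$ factors through $\If(Y')$ by homogeneous maps. The inequality then follows from Proposition~\ref{prop:smooth}.
\end{proof}

\begin{ex}
The maps of non-smoothable cobordisms can be non-zero. A homology sphere $Y$ bounds a contractible topological manifold $D$ by~\cite{Fr}. Puncturing $D$ and using Example~\ref{ex:based}, we get a cobordism $Z$ from $T^3$ to $Y\#T^3$. If $Y$ is the Poincar\'e sphere, then $Z$ is not smoothable, by Rokhlin's theorem.

Choose a smoothing $P_0$ of some $D\#M$. It is a core, so $Q_0=P_0\,\natural\,(T^2\times D^2)$ is a block. We can view $Q_0$ as a smoothing of $Z\#M$ whose incoming end has been filled by the block $T^2\times D^2$. So Proposition~\ref{prop:nest} with $r=2$ gives
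\[
\Ff_Z(\theta_{T^2\times D^2})=\pm\theta_{Q_0}\ne0.
\]
\end{ex}

\subsection{Homeomorphic smooth cobordisms}
Let $I_{\le\lambda}(Y)$ and $I_{<\lambda}(Y)$ be the subspaces of $I(Y)$ represented by cycles whose generators all have level at most $\lambda$, and less than $\lambda$, respectively. By~\eqref{eq:ineq} for product cobordisms, this finite filtration is independent of the metric and of the small perturbation.

\begin{thm}\label{thm:nil}
Let $W_0$ and $W_1$ be homeomorphic smooth cobordisms from $Y$ to $Y'$, and put $c=c(W_0)$. For a suitable choice of signs,
\[
(F_{W_0}-F_{W_1})\big(I_{\le\lambda}(Y)\big)\subset I_{<\lambda+c}(Y')\quad\text{for every }\lambda\in\R.
\]
If $Y'=Y$ and $\chi(W_0)+\sigma(W_0)=0$, then $F_{W_0}-F_{W_1}$ is nilpotent, and $F_{W_0}$ and $F_{W_1}$ have the same characteristic polynomial on every subspace of $I(Y)$ that both preserve.
\end{thm}

\begin{proof}
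By Theorem~\ref{thm:main}, we can choose the signs so that $\Ff_{W_0}=\Ff_{W_1}$. Let $x$ be a cycle supported in levels at most $\lambda$, and let $x_\lambda$ be its part in level $\lambda$. Then $\partial^\flat x_\lambda=0$, so
\[
(m_{W_0}^\flat-m_{W_1}^\flat)(x_\lambda)=\partial^\flat y
\]
for some $y$ of level $\lambda+c-1$. The cycle $(m_{W_0}-m_{W_1})(x)-\partial y$ is supported in levels less than $\lambda+c$. This proves the first claim.

If $Y'=Y$ and $c=0$, then the two maps preserve a finite filtration and agree on the associated graded space. The same is true for the induced filtration on any subspace that both preserve. The remaining claims follow.
\end{proof}

\begin{cor}\label{cor:knots}
Let $C_0$ and $C_1$ be smooth framed concordances from a knot $K$ to itself. Suppose that a homeomorphism of $S^3\times[0,1]$, fixing the boundary, carries one to the other together with its framing. Then, for a suitable choice of signs, the two induced endomorphisms of $\KHI(K)$ have the same characteristic polynomial and nilpotent difference. If $C_1$ is the product, then $C_0$ acts unipotently.
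\end{cor}

\begin{proof}
The two cobordisms given by Example~\ref{ex:knots} are homeomorphic and have $c=0$. Their maps commute with the action of the point class, so they preserve $\KHI(K)\subset I(Y_K)$. Now apply Theorem~\ref{thm:nil} with $\F=\C$.
\end{proof}

The last corollary does not mention the filtration, so its statement makes sense in Heegaard Floer theory.

\begin{qn}\label{qn:SFH}
Suppose that two special cobordisms from a balanced sutured manifold $(M,\gamma)$ to itself are homeomorphic relative to the boundary and have the homology of a product. Do the maps on $\SFH(M,\gamma)$ defined in~\cite{Juh} differ by a nilpotent map?
\end{qn}

\end{document}
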